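\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{\textbf{Elliptic dynamics on conservative $3$-flows beyond the $C^1$ topology}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed $3$-manifold with a volume form, and let $0\le\alpha\le 1/50$. We prove that a $C^{1+\alpha}$-generic divergence-free vector field without singularities is Anosov or has dense elliptic closed orbits. The case $\alpha=0$ is the theorem of Bessa and Duarte~\cite{BD}. The dichotomy follows from two perturbation results. The first is a closing lemma, in a H\"older topology, for arbitrary non-singular conservative $3$-flows. The second is a H\"older substitute for Franks' lemma, which turns a weakly hyperbolic closed orbit of any period into an elliptic one. For flows with a global cross-section the dichotomy holds for all $\alpha<2/5$.
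\end{abstract}

\noindent\emph{keywords:} Elliptic orbits, Closing lemma, H\"older topology, Volume-preserving flows.

\section{Introduction and statement of the results}

In 1977 Newhouse (\cite{N}) showed that a $C^1$-generic area-preserving diffeomorphism of a closed surface is Anosov or has dense elliptic periodic points. Arnaud (\cite{Ar}) and Saghin--Xia (\cite{SX}) studied the symplectic analogue in higher dimensions. Bessa--Duarte (\cite{BD}) proved the dichotomy for non-singular divergence-free vector fields on $3$-manifolds, and Ara\'ujo--Bessa (\cite{AB}) allowed singularities. There are related results for Hamiltonians on $4$-manifolds (\cite{BL}) and for geodesic flows of surfaces (\cite{CM}).

In all these works the dynamics is perturbed in the $C^1$ topology. The usual tools, the closing lemma (\cite{PR}) and Franks' lemma (\cite{F}), exploit the scale invariance of the $C^1$ norm. That invariance is lost in $C^{1+\alpha}$: turning a derivative by an angle $\theta$ inside a ball of radius $\delta$ costs $\theta\delta^{-\alpha}$, and the strands of a long orbit can be arbitrarily close to each other.

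Symplectic topology has given $C^\infty$ closing lemmas for Reeb flows (\cite{I}), for area-preserving maps (\cite{AI,CPZ,EH}) and, most recently, for geodesible conservative $3$-flows (Cardona--Edtmair--Prasad, \cite{CEP}). They do not cover all conservative $3$-flows, and they do not control the type of the orbits produced. To our knowledge, for no $\alpha>0$ was the $C^{1+\alpha}$ closing lemma known for general conservative $3$-flows, and for no $\alpha>0$ was the $C^{1+\alpha}$ dichotomy known, even for suspensions. We prove both for small $\alpha$.

\medskip

Let $M$ be a closed, connected, oriented Riemannian $3$-manifold with volume form $\mu$. Smooth means $C^\infty$, and $\|\cdot\|_s$ is the $C^s$ norm. Denote by $\XX^\infty_\mu(M)^*$ the set of smooth divergence-free vector fields without singularities. The first result is the closing lemma.

\begin{theorem}\label{closing}
Given $X\in\XX^\infty_\mu(M)^*$, a non-empty open set $U\subseteq M$ and $\epsilon>0$, there is $Y\in\XX^\infty_\mu(M)^*$ with $\|X-Y\|_{1+1/45}<\epsilon$ which has a closed orbit through $U$.
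\end{theorem}

Outside the Anosov case the orbit can be made elliptic.

\begin{theorem}\label{elliptic}
Let $0\le\alpha\le1/50$. Given $X\in\XX^\infty_\mu(M)^*$ which is not Anosov, a non-empty open set $U\subseteq M$ and $\epsilon>0$, there is $Y\in\XX^\infty_\mu(M)^*$ with $\|X-Y\|_{1+\alpha}<\epsilon$ which has an elliptic closed orbit through $U$.
\end{theorem}

Let $\XX^{1+\alpha}_\mu(M)$ be the closure of the smooth divergence-free fields in the $C^{1+\alpha}$ norm, and let $\XX^{1+\alpha}_\mu(M)^*$ be its open subset of non-singular fields. This is a Baire space. For $\alpha=0$ it is the space used in~\cite{BD}, by Zuppa's theorem~\cite{Z}. Our main result is the following.

\begin{theorem}\label{main}
For each $0\le\alpha\le1/50$ there is a residual subset of $\XX^{1+\alpha}_\mu(M)^*$ in which every vector field is Anosov or has elliptic closed orbits dense in $M$.
\end{theorem}

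The range is wider where a smooth closing lemma is available. Recall that a field is \emph{geodesible} if its orbits are reparametrized geodesics of some metric.

\begin{theorem}\label{wide}
Let $0\le\alpha<2/5$, and let $\mathcal V\subseteq\XX^{1+\alpha}_\mu(M)^*$ be an open set in which smooth geodesible fields are dense, for instance the set of fields with a global cross-section. Then the dichotomy of Theorem~\ref{main} holds on a residual subset of $\mathcal V$.
\end{theorem}

One would like to have Theorem~\ref{main} in every $C^r$ topology. We do not prove this, we do not claim that our exponents are optimal, and we do not treat singularities. Some restriction is inherent in the method. Our perturbations in Theorems~\ref{closing} and~\ref{elliptic} preserve the cohomology class of $\iota_X\mu$, and under this constraint both statements are false in $C^\infty$, by Herman's Diophantine examples on the torus (\cite{H}).

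To prove Theorem~\ref{closing} we first close every pseudo-orbit whose length is at most a small negative power of its jumps. If there is no such pseudo-orbit, a random perturbation at infinitely many scales creates a positive Lyapunov exponent, and Katok's closing lemma applies. To obtain ellipticity we give up keeping the orbit fixed, and we find the orbit and the perturbation together as a Brouwer fixed point.

Several ingredients come from elsewhere. The induction on the period in Proposition~\ref{random} is close to arguments in~\cite{KH,Co}, and the doubling of scales there is in the spirit of~\cite{GS}. Bounding random matrix products through a unitary representation goes back to~\cite{V}. Lemma~\ref{green} uses the weights of Combes--Thomas~\cite{CT} and the Birman--Schwinger principle. The final deduction follows the plan of~\cite{N,BD}.

\section{Preliminaries}

A closed orbit is \emph{elliptic} if the eigenvalues of its Poincar\'e map are not real. Being Anosov, and having an elliptic orbit through a given open set, are $C^1$-open properties.

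Let $P^t_X$ be the linear Poincar\'e flow, which acts on the normal bundle of $X$. An orbit is \emph{$(K,\sigma)$-hyperbolic} if its normal bundle has an invariant splitting into lines $N^s\oplus N^u$ such that, at each of its points,
$$\|P_X^t|_{N^s}\|\le Ke^{-\sigma t}\quad\text{and}\quad\|P_X^{-t}|_{N^u}\|\le Ke^{-\sigma t}\qquad(t\ge0).$$
For fixed $K,\sigma>0$ this property passes to limits of points and $C^1$ limits of non-singular fields. So the union of the $(K,\sigma)$-hyperbolic orbits of $X$ is compact, and it is a hyperbolic set by \cite[Proposition 1.1]{D}. The next lemma is Theorem~1.1 of~\cite{BD}. We include a short proof.

\begin{lemma}\label{interior}
If a hyperbolic set $\Lambda$ of $X\in\XX^\infty_\mu(M)^*$ has non-empty interior, then $X$ is Anosov.
\end{lemma}

\begin{proof}
The interior $O$ of $\Lambda$ is invariant, so it contains the stable and unstable manifolds of each of its points that is recurrent in both directions. Such points are dense in $O$. By continuity, $\overline O$ contains the local stable and unstable manifolds of all its points. Being invariant, it is then open, and so $\overline O=M$.
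\end{proof}

We use two further known results.
\begin{description}
\item[Katok's closing lemma] (\cite{K}; for flows, \cite{LY}). If an ergodic invariant probability of a smooth non-singular flow on $M$ has only one zero Lyapunov exponent, counted with multiplicity, then its support lies in the closure of the closed orbits.
\item[Bang's plank theorem] (\cite{Ba}). Finitely many slabs whose widths add up to less than $2$ cannot cover a Euclidean unit ball.
\end{description}

\medskip

We now fix $X\in\XX^\infty_\mu(M)^*$ and choose flowboxes. Let $\Sigma\subset\R^2$ be a finite union of disjoint closed discs of radius $6$, and let $\Sigma(r)$ be the union of the concentric discs of radius $r$. After multiplying $X$ and $\mu$ by constants, we can choose $\Sigma$ and an embedding of $\Sigma\times[-1,1]$ in $M$ such that:
\begin{itemize}
\item in the coordinates $(z,t)$ we have $X=\partial_t$ and $\mu=dz_1\wedge dz_2\wedge dt$;
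\item for some $T_0$, every orbit meets the interior of $\Sigma(1)\times\{0\}$ in each time interval of length $T_0$.
\end{itemize}
To obtain this, take disjoint transversal discs whose interiors meet every orbit (\cite{BW}). Cover large compact parts of them by small equal discs in area-preserving coordinates, and separate these discs by flowing them for different small times.

The holonomies between the sections $\Sigma\times\{t\}$ preserve area. The letters $C,c$ denote positive constants, which may change from line to line. They never depend on the orbit under study or on the small parameters $d,\theta,\lambda$ below.

Let $R_\xi$ be the rotation by the angle $\xi$, and $J=R_{\pi/2}$. For a smooth function $H$ supported in $\Sigma(5)$, \emph{inserting $H$ in the layer $(a,b)$} means adding the vector field $\zeta(t)J\nabla H(z)$, where $\zeta\ge0$ is smooth, supported in $(a,b)$, and has integral $1$. This field is divergence-free, and for a fixed layer its $C^{1+\alpha}$ norm is at most $C\|H\|_{2+\alpha}$. The passage through the layer becomes the time-one map of $J\nabla H$.

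\medskip

We end this section with a symmetry of the linearized equation. Let $A_k\in SL(2,\R)$, and consider sequences in $\R^2$ that satisfy
\begin{equation}\label{linear}
v_{k+1}=A_k(v_k+J\varphi_k),\qquad m_k=v_k+\tfrac12J\varphi_k .
\end{equation}
Then $m_{k+1}-\frac12J\varphi_{k+1}=A_k(m_k+\frac12J\varphi_k)$, and $A_k$ preserves the form $\ip{J\cdot}{\cdot}$. Evaluate this form on two solutions and sum over $k$. This gives
\begin{equation}\label{sym}
\sum_k\ip{m_k}{\varphi'_k}=\sum_k\ip{m'_k}{\varphi_k},
\end{equation}
both for indices in $\Z/N\Z$ and for square-summable solutions on $\Z$.

\section{Perturbation lemmas}

We begin with linear algebra. Give $E=(\R^2)^N$ and $E\times E$ their Euclidean norms. A subspace $\LL\subset E\times E$ is \emph{Lagrangian} if it has dimension $2N$ and any two of its elements $(m,\varphi)$, $(m',\varphi')$ satisfy~(\ref{sym}). In that case $\LL^\perp=\{(\psi,-\xi):(\xi,\psi)\in\LL\}$.

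Think of $m$ as a displacement of $N$ points and of $\varphi$ as the forces which produce it. The next lemma says that points which cannot be pulled apart do not need different forces.

\begin{lemma}\label{partition}
Let $\LL$ be Lagrangian and $\kappa=N^{-2}/10$. There is a partition of the $N$ indices into blocks with the following properties, where $F\subseteq E$ is the space of vectors that are constant on each block and $\LL_F=\LL\cap(E\times F)$.
\begin{description}
\item[1)] If $j,k$ are in different blocks, then some $(m,\varphi)$ in the unit ball of $\LL_F$ has $|m_j-m_k|\ge\kappa$.
\item[2)] There is a linear map $r\mapsto(m(r),\varphi(r))$ from $E$ to $\LL$ such that
$$\varphi(r)-r\in F,\qquad|m(r)|\le3\sqrt N\,|r|,\qquad|\varphi(r)|\le3|r|.$$
\end{description}
\end{lemma}

\begin{proof}
For any partition let $D(j,k)$ be the maximum of $|m_j-m_k|$ on the unit ball of the corresponding $\LL_F$. This is a pseudo-metric, and it can only decrease when blocks are merged. Start with singletons. As long as there are $j,k$ in different blocks with $D(j,k)<\kappa$, merge these two blocks. The final partition satisfies 1).

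Just before two blocks $B',B''$ are merged, any two indices of $B'\cup B''$ are joined by a chain of fewer than $N$ steps, each with $D<\kappa$. The merge removes from $F$ two orthonormal vectors $u$. Each $\ip um$ is a coordinate of the difference between the averages of $m$ on $B'$ and on $B''$, times a factor at most $\sqrt N$. Hence $|\ip um|\le\eta:=N^{3/2}\kappa$ on the unit ball of $\LL_F$, for the space $F$ before the merge.

Let $u_1,u_2,\dots$ be all the removed vectors. They form an orthonormal basis of the final $F^\perp$. Let $F_t$ be the space just before the merge which removed $u_t$, and let $\Pi_t$ be the orthogonal projection onto $F_t$. Represent the functional $\ip{u_t}m$ on $\LL_{F_t}$ by a vector $(a_t,b_t)\in\LL_{F_t}$ of norm at most $\eta$. Then $(u_t-a_t,-b_t)$ lies in $\LL_{F_t}^\perp=\LL^\perp+(0\times F_t^\perp)$. So there is $(\xi_t,\psi_t)\in\LL$ with
$$\psi_t=u_t-a_t,\qquad|a_t|\le\eta,\qquad|\Pi_t\xi_t|\le\eta .$$
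If $u_s$ was removed at an earlier merge than $u_t$, then $u_t\in F_s$, and~(\ref{sym}) gives
$$\ip{\xi_t}{u_s}=\ip{\Pi_s\xi_s}{u_t}-\ip{\xi_s}{a_t}+\ip{\xi_t}{a_s}.$$
These $u_s$ span $F_t^\perp$. Therefore $\Xi=\max_t|\xi_t|$ satisfies $\Xi\le\eta+\sqrt{2N}(\eta+2\eta\Xi)$. Since $\eta=N^{-1/2}/10$, we get $\Xi\le1$.

To $w=\sum c_tu_t\in F^\perp$ associate $(m,\varphi)=\sum c_t(\xi_t,\psi_t)$. Then $|m|\le\sqrt{2N}|w|$ and $|\varphi-w|\le\sqrt{2N}\eta|w|\le|w|/2$. So, given $r$, there is a unique $w$ with $\varphi-r\in F$, and it has $|w|\le2|r|$. This proves 2).
\end{proof}

A \emph{$d$-loop} is a finite cyclic sequence of orbit segments of $X$, of positive length and with endpoints in $\Sigma(2)\times\{0\}$, such that each segment ends within distance $d$ of the start of the next. Its \emph{duration} is the sum of their times. Put $\beta_0=1/45$. We call $Y\in\XX^\infty_\mu(M)^*$ \emph{admissible} if $Y=X$ outside $\Sigma\times[0,1]$.

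\begin{proposition}[Short loop perturbation]\label{short}
Let $\epsilon>0$, and let $d>0$ be small enough. For every $d$-loop of duration at most $T=d^{-1/21}$ there is an admissible $Y$ with $\|X-Y\|_{1+\beta_0}<\epsilon$ which has a closed orbit passing within $2\sqrt d$ of the start of each segment.
\end{proposition}

\begin{proof}
Not counting the ends of its segments, the loop crosses $\Sigma\times\{0\}$ at most $T/2$ times. So there is $r_0\in[3,4]$ such that every crossing is either in $\Sigma(r_0-1/T)$ or outside the interior of $\Sigma(r_0)$. Let $x_k$, $k\in\Z/N\Z$, be the successive crossings of the first kind. Then $N\le T$.

Let $f_k$ be the holonomy from a neighbourhood of $x_k$ to the next such crossing, or to the end of the segment. Its flight time is bounded, and $|f_k(x_k)-x_{k+1}|\le d$. With $A_k=Df_k(x_k)$ we can write
$$f_k(x_k+w)=x_{k+1}+A_k\big(w+q_k(w)\big),\qquad|q_k(w)|\le C_0(d+|w|^2).$$
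Put
$$\rho=\sqrt d,\qquad\sigma=N^{-4}/10,\qquad e=1500\,C_0N^5\rho^2 .$$
Both $e/(\sigma\rho)$ and $\rho T$ tend to $0$ with $d$.

The pairs $(m/\rho,\varphi/e)$ which come from $N$-periodic solutions of~(\ref{linear}) form a Lagrangian subspace, since they are parametrized by $v\in E$. Apply Lemma~\ref{partition} to it. For $j,k$ in different blocks, 1) shows that the condition $|x_j+m_j-x_k-m_k|<\sigma\rho$ confines a point of $\LL_F$ to a slab of width at most $2\sigma/\kappa=2N^{-2}$. There are fewer than $N^2/2$ such pairs. By Bang's theorem there is a solution $(m^0,\varphi^0)$ with $\varphi^0\in F$, $|m^0|\le\rho$, $|\varphi^0|\le e$ and
\begin{equation}\label{apart}
|x_j+m^0_j-x_k-m^0_k|\ge\sigma\rho\qquad\text{for $j,k$ in different blocks.}
\end{equation}

Given $r\in E$ with $|r|\le5C_0\sqrt N\rho^2$, add to $(m^0,\varphi^0)$ the solution which 2) associates with $r/e$. We get a solution $(m,\varphi)$ of~(\ref{linear}), linear in $r$ up to a constant, with
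$$u:=J(\varphi-r)\in F,\qquad|m-m^0|\le3\sqrt N\,\frac\rho e\,|r|\le\frac{\sigma\rho}{10},\qquad|u|,|\varphi|\le2e .$$
Its component $v=m-\frac12J\varphi$ satisfies $|v_k+u_k|\le2\rho$. So the continuous map $r\mapsto(J^{-1}q_k(v_k+u_k))_k$ sends the ball of allowed $r$ into itself. At a Brouwer fixed point, the points $y_k=x_k+v_k$ satisfy
$$y_{k+1}=f_k(y_k+u_k).$$
By~(\ref{apart}), points $y_j,y_k$ from different blocks are at least $\sigma\rho/2$ apart.

Let $\delta=\sigma\rho/10$. Each component of the union of the discs $B(y_k,\delta)$ has diameter at most $2N\delta$ and contains points of only one block. On each component take the affine function which vanishes at one of its points and whose Hamiltonian field is the common value of the $u_k$. Multiply it by a mollified indicator function, equal to $1$ within $\delta/3$ of the $y_k$ and to $0$ beyond $2\delta/3$. The resulting $H$ has a time-one map sending each $y_k$ to $y_k+u_k$, and
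$$\|H\|_{2+\beta_0}\le CNe\,\delta^{-1-\beta_0}\le CN^{10+4\beta_0}\rho^{1-\beta_0}\le Cd^{8/945}.$$
Insert $H$ in the layer $(0,1)$. Since $\rho T\to0$, the choice of $r_0$ ensures that the trajectory from $y_k+u_k$ to $y_{k+1}$ does not meet the support of $H$ at an intermediate crossing. Hence the $y_k$ lie on a closed orbit.
\end{proof}

When there are no short loops we use random perturbations. Let
$$\mathsf U_a=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad\mathsf L_b=\begin{pmatrix}1&0\\b&1\end{pmatrix}.$$
For $0<\theta\le1$ let $\nu_\theta$ be the law of $\mathsf U_a\mathsf L_b$, with $a,b$ independent and uniform on $[-\theta,\theta]$.

\begin{lemma}\label{matrices}
Let $B_0,B_1,\dots\in SL(2,\R)$ be arbitrary, and let $S_1,S_2,\dots$ be independent with law $\nu_\theta$. Then, with absolute constants,
\begin{description}
\item[1)] $\EE\log\|B_nS_n\cdots B_1S_1B_0\|\ge c\,\theta^2n$;
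\item[2)] $\EE\log\|B_1S_1B_0\|\ge\log\|B_1\|+\log\|B_0\|-2\log(1/\theta)-C$.
\end{description}
\end{lemma}

\begin{proof}
1) Let $\pi(A)f=f\circ A^{-1}$ on $L^2(\R^2)$, and put $P=\EE\pi(\mathsf U_a)$, $Q=\EE\pi(\mathsf L_b)$. For real $\xi$ and $s=\sin(\theta\xi)/(\theta\xi)$ we have
$$|e^{2i\xi}-1|^2\le C\theta^{-2}(1-s^2)\qquad\text{and}\qquad(1-s)^2\le C(1-s^2).$$
Let $\|f\|=1$ and $\Delta^2=1-\|PQf\|^2$. By the spectral theorem for the two one-parameter groups, each of
$$\|\pi(\mathsf L_2)f-f\|,\qquad\|Qf-f\|,\qquad\|\pi(\mathsf U_2)Qf-Qf\|$$
is at most $C\Delta/\theta$. So $\mathsf U_{\pm2}$ and $\mathsf L_{\pm2}$ change the probability $p=|f|^2dz$ of any set by at most $C\Delta/\theta$.

Let $V=\{|z_1|<|z_2|\}$ and $V'=\{|z_1|>|z_2|\}$. The sets $\mathsf U_{\pm2}V$ are disjoint subsets of $V'$, and the sets $\mathsf L_{\pm2}V'$ are disjoint subsets of $V$. Hence $p(V')\ge2p(V)-C\Delta/\theta$ and $p(V)\ge2p(V')-C\Delta/\theta$. Adding, we get $\Delta\ge c\theta$. Thus $\|\EE\pi(S_1)\|\le1-c\theta^2$.

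If $f$ is the normalized indicator of the unit disc, then $\ip{\pi(A)f}f\ge1/\|A\|$. So the product $A$ in 1) satisfies $\EE\|A\|^{-1}\le(1-c\theta^2)^n$, and Jensen's inequality concludes.

2) For suitable unit vectors $u,w$ we have $\|B_1S_1B_0\|\ge\|B_1\|\|B_0\|\,|\ip{S_1u}w|$, and
$$\ip{S_1u}w=\ip uw+a\,u_2w_1+b\,u_1w_2+ab\,u_1w_1 .$$
As a polynomial in $a/\theta$ and $b/\theta$, this has a coefficient of modulus at least $c\theta^2$. Now apply twice the inequality $\frac12\int_{-1}^1\log|c_0+c_1x|\,dx\ge\log\max(|c_0|,|c_1|)-C$.
\end{proof}

\begin{proposition}[Random perturbation]\label{random}
Given a non-empty open set $O\subset\Sigma(1)$ and $\epsilon>0$, there is an admissible $Y$ with $\|X-Y\|_{1+\beta_0}<\epsilon$ which has a closed orbit through $O\times\{0\}$.
\end{proposition}

\begin{proof}
Suppose there is no such $Y$. Fix a closed square $B$ and $\rho_0>0$ such that the $3\rho_0$-neighbourhood of $B$ lies in $O$. Constants may now depend on $B$. Let $d$ be small and $T=d^{-1/21}$. By Proposition~\ref{short}, no $d$-loop of duration at most $T$ has a segment starting within $2\rho_0$ of $B$.

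\medskip\noindent\emph{Step 1: the perturbation.} For $j\ge0$ put
$$d_j=(d/2)^{(3/2)^j},\qquad\theta_j=d_j^{(j+1)/44},\qquad\eta_j=10^{-j-2}.$$
Divide $B$ into equal closed squares of side $\delta_j\in[d_j/8,d_j/4]$, the \emph{cells of level $j$}. The \emph{core} of a cell is the concentric square of side $(1-\eta_j)\delta_j$.

For each cell of each level choose, all independently, a matrix $S$ with law $\nu_{\theta_j}$ and a vector $w$ uniform in $[-\theta_j/\eta_j,\theta_j/\eta_j]^2$. If $z_0$ is the centre of the cell, the map
\begin{equation}\label{affine}
z\mapsto z_0+S(z-z_0)+\delta_jw
\end{equation}
is the time-one map of a quadratic Hamiltonian, of size at most $C\theta_j\delta_j^2/\eta_j$ on the cell. Cut it off inside the cell, keeping it unchanged within $\eta_j\delta_j/4$ of the core. As $\theta_j/\eta_j^2$ is small, the time-one map still equals~(\ref{affine}) on the core.

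Let $h_j$ be the time-one map of the sum of these Hamiltonians over the cells of level $j$. Insert this sum in the layer $(1-2^{-j-1},1-2^{-j-2})$, using a rescaled copy of a fixed $\zeta$. For $s\ge1$ the added field has $C^s$ norm at most $C_s^{j+1}\theta_j\delta_j^{1-s}$. These bounds are summable in $j$ for every $s$, and for $s=1+\beta_0$ their sum tends to $0$ with $d$.

So every choice $\omega$ of the parameters gives a smooth admissible $Y$ with $\|X-Y\|_{1+\beta_0}<\epsilon/2$. Its passage map over $B$ is $h=\cdots\circ h_1\circ h_0$. For small $d$ we have $|h-\mathrm{id}|\le d/2$, and every composition of consecutive $h_j$ is $2$-bi-Lipschitz.

\medskip\noindent\emph{Step 2: separation.} Let $B^{(j)}$ be the $2^{-j}\rho_0$-neighbourhood of $B$. We claim the following for every $\omega$ and $j$.
\begin{quote}
If an orbit of $Y$ crosses $\Sigma\times\{0\}$ at $z$ and at $z'$, at different times at most $2^jT$ apart, and one of the two points is in $B^{(j)}$, then $|z-z'|>d_j$.
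\end{quote}
For $j=0$ a counterexample would give a forbidden $d$-loop, because $|h-\mathrm{id}|\le d/2$.

Assume the claim for $j$. Let $z$ and then $z'$ be a counterexample for $j+1$; both are in $B^{(j)}$. Every intermediate crossing occurs within time $2^jT$ of one of them, so it is at distance more than $d_j-d_{j+1}\ge d_j/2$ from $z$. Insert in the layer $(0,1/2)$ a cut-off affine Hamiltonian, supported in $B(z,d_j/4)$, whose time-one map sends $z'$ to $z$. This closes the orbit. It costs at most $Cd_{j+1}d_j^{-1-\beta_0}<\epsilon/2$ in $C^{1+\beta_0}$, contrary to our assumption. The claim follows.

\medskip\noindent\emph{Step 3: conditioning.} Let $\mathcal P$ be the first return map of $X$ to $B\times\{0\}$, and $\tau$ its return time. At almost every point $\mathcal P$ is defined and is locally a holonomy. It preserves area, $\log\|D\mathcal P\|\le C\tau$, and the mean of $\tau$ is at most $\bar\tau=\mu(M)/\operatorname{area}(B)$. The return map of $Y$ is $G=\mathcal P\circ h$, with return time $\tau\circ h$.

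Choose $z$ uniformly in $B$, independently of $\omega$. The time $T_n$ taken by $n$ returns of $z$ has $\EE T_n\le n\bar\tau$. Put
$$\ell_n=\EE\log\|DG^n(z)\|.$$
The \emph{$n$-itinerary} is the family of points
$$y_{k,j}=h_{j-1}\circ\cdots\circ h_0(G^kz),\qquad0\le k<n,\quad j\ge0.$$
It determines the points $h(G^kz)=\lim_jy_{k,j}$, and hence $T_n$. Call $(k,j)$ \emph{good} if $y_{k,j}$ lies in the core of a cell of level $j$ and
$$|y_{k,j+1}-y_{k,j}|_\infty\le\delta_j\theta_j(\eta_j^{-1}-2).$$
Note that $|(S-I)(y-z_0)|_\infty\le2\theta_j\delta_j$ on the cell. For each $\omega$ the point $y_{k,j}$ is uniform in $B$, so $(k,j)$ fails to be good with probability at most $2\eta_j+8\eta_j=10\eta_j$.

Call a good pair $(k,j)$ \emph{free} if no other point $y_{k',j}$ of the itinerary lies in the same cell. By Step 2,
\begin{equation}\label{free}
\text{if $T_n\le2^jT$, then every good pair $(k,j)$ is free.}
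\end{equation}

Suppose that a measurable rule, depending only on the itinerary, selects finitely many free pairs, and thus finitely many cells. Condition on the itinerary and on the parameters of all other cells. \emph{Then the matrices $S_1,\dots,S_p$ of the selected cells are independent and have their original laws.}

To see this, fix one of the countably many possible lists of selected pairs and cells, ordered as the orbit meets them. Fix also $z$ and the other parameters. Suppose the $i$-th cell has centre $z_i$ and side $\delta$, and is entered at $y_i$. Replace its parameter $w_i$ by
$$w_i'=w_i+(S_i-I)(y_i-z_i)/\delta,$$
so that $y_i$ is sent to $y_i+\delta w_i'$. Each selected cell is used only once. So on the event considered, $y_i$ is a function of $w_1',\dots,w_{i-1}'$, and the whole itinerary is a function of $w'$. The substitution is thus triangular and preserves Lebesgue measure. Goodness ensures that $w_i$ is in its allowed square whatever $S_i$ is. In the new variables, therefore, the event is the product of a set of values of $w'$ with the full range of the $S_i$. This proves the assertion.

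By the chain rule, $DG^n(z)=B_pS_p\cdots B_1S_1B_0$, where the matrices $B_i\in SL(2,\R)$ are fixed by the conditioning.

\medskip\noindent\emph{Step 4: the first scale.} Let $n_0=\lfloor T/(10\bar\tau)\rfloor$. With probability at least $9/10$ we have $T_{n_0}\le T$. In that case select all good pairs $(k,0)$; otherwise select none. The selected pairs are free by~(\ref{free}), and their expected number is at least $4n_0/5$. Lemma~\ref{matrices} 1) gives
\begin{equation}\label{start}
\ell_{n_0}\ge c\,\theta_0^2n_0\ge c\,d^{1/22-1/21}.
\end{equation}

\medskip\noindent\emph{Step 5: doubling.} Let $n\ge n_0$, and consider the $2n$-itinerary. Let $j_0\ge0$ be the least integer with $T_{2n}\le2^{j_0}T$. Let $j\ge j_0$ be the least integer for which $(n,j)$ is good; it exists almost surely. Select only the free pair $(n,j)$. Then $DG^{2n}(z)=B_1S_1B_0$, with
$$\|B_0\|\ge\tfrac12\|DG^n(z)\|,\qquad\|B_1\|\ge\tfrac14\|DG^n(G^nz)\|.$$
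Since $G$ preserves area, Lemma~\ref{matrices} 2) yields $\ell_{2n}\ge2\ell_n-2\EE\log(1/\theta_j)-C$.

Now $\log(1/\theta_j)\le C2^{3j/4}\log(1/d)$. Also $2^{j_0}\le1+2T_{2n}/T$, and $j>j_0$ implies that $(n,j-1)$ is not good. By Jensen's inequality,
$$\EE\,2^{3j/4}\le(1+2\EE T_{2n}/T)^{3/4}+\sum_{i\ge1}2^{3i/4}\,10\eta_{i-1}\le C(n/n_0)^{3/4}.$$
Thus $\ell_{2n}\ge2\ell_n-C(n/n_0)^{3/4}\log(1/d)$. Iterating and using~(\ref{start}), we find for all $i\ge0$ that
$$2^{-i}\ell_{2^in_0}\ge c\,d^{-1/462}-C\log(1/d),$$
and the right side is positive for small $d$.

By Kingman's theorem, for some $\omega$ the map $G$ has a positive Lyapunov exponent on a subset of $B$ of positive area. The return time is integrable, and $Y$ preserves volume. So $Y$ has two non-zero exponents on the orbits of almost all these points, which fill a set of positive volume. Katok's closing lemma, applied to the ergodic components of that set, gives a closed orbit of $Y$ through $O\times\{0\}$. This is a contradiction.
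\end{proof}

We turn to the creation of elliptic orbits. Let $(A_k)_{k\in\Z}$ be a periodic sequence in $SL(2,\R)$, bounded by a fixed constant. Call it \emph{hyperbolic} if its product over a period is hyperbolic. This is equivalent to the invertibility on $\ell^2(\Z,\R^2)$ of the operator
$$(Lv)_k=A_k^{-1}v_{k+1}-v_k .$$
In that case put $\lambda=\|L^{-1}\|^{-1}\le C$. For bounded $g$, we write $L^{-1}g$ for the unique bounded solution of $Lv=g$. For a small constant $c_0$, define
$$|v|_*=\sup_j\Big(\sum_ke^{-2c_0\lambda|k-j|}|v_k|^2\Big)^{1/2}.$$
Then $\sup|v_k|\le|v|_*\le C\lambda^{-1/2}\sup|v_k|$.

\begin{lemma}\label{green}
Let $(A_k)$ be hyperbolic.
\begin{description}
\item[1)] We have $|L^{-1}g|_*\le2\lambda^{-1}|g|_*$. If $g$ is supported at $k$, then $|(L^{-1}g)_j|\le2\lambda^{-1}e^{-c_0\lambda|j-k|}|g_k|$.
\item[2)] There are constants $c_1,C_1>0$ such that, if $\lambda$ is small, the following holds with $\lambda_1=c_1\lambda$. The sequences $(A_kR_\xi)$, $|\xi|\le\lambda_1$, are hyperbolic. Moreover, there are an interval $W\subset\Z$ with $|W|\le C_1/\lambda$, an angle $0<\vartheta\le C_1\lambda$, and a sign, such that
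$$v_{k+1}=A_kR_{\pm(\vartheta\mathbf 1_W(k)-\lambda_1)}\,v_k$$
has a non-zero square-summable solution.
\end{description}
\end{lemma}

\begin{proof}
1) Conjugating $L$ by the weight $e^{-c_0\lambda|k-j|}$ changes it by an operator of norm at most $Cc_0\lambda\le\lambda/2$. So $L$ is invertible on the weighted $\ell^2$ space, with inverse of norm at most $2/\lambda$. Both assertions follow.

2) Take $v\ne0$ with $\|Lv\|\le2\lambda\|v\|$. Choose functions $\chi_i$ on $\Z$, supported in intervals of length $C/\lambda$, with $\sum_i\chi_i^2=1$ and $\sum_i(\chi_i(k+1)-\chi_i(k))^2\le\lambda^2$. Then $\sum_i\|L(\chi_iv)\|^2\le C\lambda^2\|v\|^2$. Replacing $v$ by a suitable $\chi_iv$, we may assume that $\|Lv\|\le C\lambda\|v\|$, and that $v$ and $Lv$ are supported in an interval $W$ with $|W|\le C/\lambda$.

The operator $\Gamma=L^{-1}J+\frac12J$ sends $\varphi$ to $m$ in~(\ref{linear}), so it is symmetric by~(\ref{sym}). Testing it on $J^{-1}Lv$ shows that $\mathbf 1_W\Gamma\mathbf 1_W$ has an eigenvalue of modulus at least $c/\lambda$. Suppose this eigenvalue is positive; the negative case gives the other sign in the same way.

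Replacing $A_k$ by $A_kR_\xi$, with $|\xi|\le\lambda_1$, changes $L$ by at most $Cc_1\lambda$. For small $c_1$ the new operator is invertible, and $\Gamma$ changes by at most $Cc_1/\lambda$. So for $\xi=-\lambda_1$ the compression of $\Gamma$ to $W$ has an eigenvalue $1/t$ with $0<t\le C\lambda$. The corresponding solution of~(\ref{linear}) has $\varphi=t\mathbf 1_Wm$. For $k\in W$ this means
$$v_k+J\varphi_k=(I+\tfrac t2J)(I-\tfrac t2J)^{-1}v_k=R_\vartheta v_k,\qquad\vartheta=2\arctan(t/2).\qedhere$$
\end{proof}

\begin{proposition}[Weak hyperbolicity perturbation]\label{weak}
Let $0<\beta\le1$, $0\le\alpha<2\beta/(2+3\beta)$ and $\epsilon>0$. There are $\epsilon_0,K,\sigma>0$ with the following property. If $Y$ is admissible, $\|X-Y\|_{1+\beta}\le\epsilon_0$, and $\gamma$ is a closed orbit of $Y$, then one of the following holds:
\begin{description}
\item[a)] $\gamma$ is $(K,\sigma)$-hyperbolic;
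\item[b)] some $Z\in\XX^\infty_\mu(M)^*$ with $\|Y-Z\|_{1+\alpha}<\epsilon$ has an elliptic closed orbit within Hausdorff distance $\epsilon$ of $\gamma$.
\end{description}
\end{proposition}

\begin{proof}
For small $\epsilon_0$, the successive crossings $x_k$ of $\gamma$ with $\Sigma(2)\times\{-1\}$ are separated by bounded times. The holonomies $f_k$ from $x_k$ to $x_{k+1}$ are defined on discs of uniform radius and are uniformly bounded in $C^{1+\beta}$. Let $A_k=Df_k(x_k)$, and let $N$ be the period of the sequence $(x_k)$.

If $\gamma$ is elliptic, then b) holds with $Z=Y$. If it is parabolic, a $C^\infty$-small rotation about $x_0$, of the right sign and supported away from the other crossings, makes it elliptic. So assume that $(A_k)$ is hyperbolic.

If $g$ is supported at $k$, then $L^{-1}g$ consists of the forward iterates of the stable component of $g_k$ and, up to sign, the backward iterates of its unstable component. By Lemma~\ref{green} 1), a lower bound on $\lambda$ thus gives a) with uniform constants. It remains to prove b) when $\lambda$ is small. We treat the sign $+$ in Lemma~\ref{green} 2); for the other sign, change the signs of the Hamiltonians below. Put
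$$\theta=3C_1\lambda,\qquad\rho=c_2\lambda^{1/\beta},\qquad\delta=c_3\lambda^{3/2}\rho,$$
where $c_2$ and then $c_3$ will be taken small.

\medskip\noindent\emph{Step 1: a perturbation for each candidate orbit.} Let $\mathcal B$ be the compact convex set of $N$-periodic sequences $v$ with $|v|_*\le\rho$. Fix $(v,s)\in\mathcal B\times[0,1]$, and put $y_k=x_k+v_k$.

For a finite set $I\subset\R$, let $\psi_I$ be the mollification at scale $\delta$ of the function $\max\{0,\min\{1,3-\operatorname{dist}(\cdot,I)/\delta\}\}$. It takes values in $[0,1]$, equals $1$ near $I$, vanishes beyond distance $4\delta$ from $I$, and is $1/\delta$-Lipschitz. Define $h_I$ by $h_I''=\theta\psi_I$ and $h_I(0)=h_I'(0)=0$. Fix a smooth function $\chi\ge0$, supported in $\Sigma(4)$ and equal to $1$ on $\Sigma(3)$. Set
$$H_1(z)=s\,\chi(z)\,h_{I_1}(z_1),\qquad H_2(z)=s\,\chi(z)\,h_{I_2}(z_2).$$
Here $I_1$ is the set of first coordinates of the $y_k$, $k\in W$, and $I_2$ is the set of second coordinates of their images under the time-one map of $H_1$. Insert $H_1$ in the layer $(-1,-1/2)$ and $H_2$ in the layer $(-1/2,0)$ of $Y$. Call the result $Z_{v,s}$. It depends continuously on $(v,s)$.

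Since $\theta|W|\le C$, the functions $h_{I_i}$ and $h_{I_i}'$ are $O(\delta)$ on the projections of $\Sigma$. Hence, everywhere,
\begin{equation}\label{convex}
|\nabla H_i|\le C\delta\qquad\text{and}\qquad\operatorname{Hess}H_i\ge-C\delta\,\mathrm{Id}.
\end{equation}
Moreover,
$$\|Y-Z_{v,s}\|_{1+\alpha}\le C(\theta\delta^{-\alpha}+\delta)\le C\lambda^{1-\alpha(3/2+1/\beta)},$$
which tends to $0$ with $\lambda$ by the hypothesis on $\alpha$.

Let $\hat f_k$ be the holonomy of $Z_{v,s}$ which corresponds to $f_k$. It is a composition of boundedly many holonomies of $Y$ and time-one maps of the $H_i$, so $|\hat f_k-f_k|\le C\delta$. The equations $y_{k+1}=\hat f_k(y_k)$ take the form $Lv=g(v,s)$, where $g$ is periodic and $|g_k|\le C(\delta+|v_k|^{1+\beta})$. By Lemma~\ref{green} 1), for small $c_2,c_3$,
\begin{equation}\label{into}
|L^{-1}g(v,s)|_*\le C\lambda^{-1}\big(\delta\lambda^{-1/2}+\rho^{1+\beta}\big)\le\rho .
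\end{equation}

\medskip\noindent\emph{Step 2: the rotation number increases.} Represent directions by angles in $\R$, modulo $\pi$. Choose periodically lifts $F_k:\R\to\R$ of the actions of the $A_k$, and let $\hat F_k$ be the nearby lifts for $D\hat f_k(y_k)$. Let $\operatorname{rot}(v,s)$ be the translation number of $\hat F_{N-1}\circ\cdots\circ\hat F_0$. It is continuous in $(v,s)$. Let $r_0\in\pi\Z$ be the translation number of $F_{N-1}\circ\cdots\circ F_0$.

The trajectory from $y_k$ to $\hat f_k(y_k)$ stays $C\rho$-close to $\gamma$. So the derivative of each holonomy of $Y$ along it is $C\rho^\beta$-close to the one along $\gamma$. The flow of $H_i$ turns a unit vector $e$ with angular speed $\ip{\operatorname{Hess}H_i\,e}e$, which is at least $-C\delta$ by~(\ref{convex}). If $s=1$ and $k\in W$, the first two maps applied to $y_k$ are shears with derivatives $\mathsf L_\theta$ and $\mathsf U_{-\theta}$. Together they increase every angle by at least $\theta/2>\vartheta$.

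All these lifts are increasing and uniformly bi-Lipschitz, and $C\rho^\beta\le\lambda_1$ for small $c_2$. Therefore, for every angle $\xi$,
\begin{align}
F_k(\xi-\lambda_1)\le\hat F_k(\xi)&\le F_k(\xi+\lambda_1)&&\text{if }s=0,\label{s0}\\
\hat F_k(\xi)&\ge F_k\big(\xi+\tfrac\theta2\mathbf 1_W(k)-\lambda_1\big)&&\text{if }s=1.\label{s1}
\end{align}
The sequences $(A_kR_\xi)$, $|\xi|\le\lambda_1$, are all hyperbolic, so they all have translation number $r_0$. By~(\ref{s0}), $\operatorname{rot}(v,0)=r_0$.

We claim that $\operatorname{rot}(v,1)>r_0$. Let $\xi^u_k<\xi^s_k<\xi^u_k+\pi$ be invariant lifts of the unstable and stable directions for the maps $F_k(\cdot-\lambda_1)$, and let $a=\min W$. The solution in Lemma~\ref{green} 2) is square-summable, so it is unstable before $W$ and stable after $W$. Its lifted direction, started at $\xi^u_a$, is thus at least $\xi^s_k$ after $W$.

By~(\ref{s1}), the orbit $(\xi_k)$ of $\xi^u_a$ under the $\hat F_k$ is strictly above $\xi^s_k$ after $W$. Using~(\ref{s1}) again, we get $\liminf(\xi_k-\xi^u_k)\ge\pi$. Also by~(\ref{s1}), $\operatorname{rot}(v,1)\ge r_0$. If equality held, the map $\hat F_{a+N-1}\circ\cdots\circ\hat F_a-r_0$ would have a fixed point in $[\xi^u_a,\xi^u_a+\pi)$. That point would bound the orbit of $\xi^u_a$, which is impossible. This proves the claim.

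\medskip\noindent\emph{Step 3: the fixed point.} By compactness, there is $r_1\in(r_0,r_0+\pi)$ with $r_1<\operatorname{rot}(v,1)$ for all $v\in\mathcal B$. By~(\ref{into}), the continuous map
$$(v,s)\mapsto\Big(L^{-1}g(v,s),\ \max\big\{0,\min\{1,\,s+r_1-\operatorname{rot}(v,s)\}\big\}\Big)$$
sends $\mathcal B\times[0,1]$ into itself. At a Brouwer fixed point $s$ can be neither $0$ nor $1$, so $\operatorname{rot}(v,s)=r_1\notin\pi\Z$. There the $y_k$ lie on a closed orbit of $Z_{v,s}$, which is $C\rho$-close to $\gamma$ and whose linearized return map fixes no direction. This orbit is elliptic.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{closing}]
Pick $p\in U$. Its past orbit meets the interior of $\Sigma(1)\times\{0\}$. So there is a non-empty open set $O\subset\Sigma(1)$ such that, for all $Y$ close enough to $X$, the $Y$-orbit of each point of $O\times\{0\}$ meets $U$. Now apply Proposition~\ref{random}. Note that the field obtained is admissible.
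\end{proof}

\begin{proof}[Proof of Theorem~\ref{elliptic}]
We have $\alpha\le1/50<2/93=2\beta_0/(2+3\beta_0)$, and $\alpha<\beta_0$. Suppose that the conclusion fails for $U$ and $\epsilon$. Choose a non-empty open set $U'$ and $0<\epsilon'<\epsilon/2$ such that the $2\epsilon'$-neighbourhood of $U'$ lies in $U$. Let $K,\sigma$ be given by Proposition~\ref{weak} for $\beta_0$, $\alpha$ and $\epsilon'$.

Let $p\in U'$. By the previous proof there are admissible fields $Y_n\to X$ in $C^{1+\beta_0}$, with closed orbits $\gamma_n$ through points $p_n\to p$. For large $n$, alternative b) of Proposition~\ref{weak} would give a field $\epsilon$-close to $X$ with an elliptic orbit through $U$. Hence $\gamma_n$ is $(K,\sigma)$-hyperbolic, and in the limit so is the $X$-orbit of $p$.

Thus $U'$ is contained in a hyperbolic set of $X$. By Lemma~\ref{interior}, $X$ is Anosov, which is a contradiction.
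\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(U_n)$ be a countable basis of non-empty open subsets of $M$. Let $\mathcal O_n\subseteq\XX^{1+\alpha}_\mu(M)^*$ be the set of fields which are Anosov or have an elliptic closed orbit through $U_n$. This set is open. It is dense by Theorem~\ref{elliptic}, since smooth fields are dense. The residual set $\bigcap_n\mathcal O_n$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wide}]
By~\cite{CEP}, every smooth geodesible divergence-free field without singularities is a $C^\infty$ limit of divergence-free fields whose closed orbits are equidistributed, and hence dense in $M$. So the smooth fields with dense closed orbits are dense in $\mathcal V$.

Let $X$ be such a field, and apply Proposition~\ref{weak} with $Y=X$ and $\beta=1$, which allows any $\alpha<2/5$. If $X$ is not in the closure of the fields with an elliptic orbit through $U_n$, then all closed orbits through some smaller open set are $(K,\sigma)$-hyperbolic, with the same constants. Their closure is a hyperbolic set with interior, so $X$ is Anosov by Lemma~\ref{interior}. Hence $\mathcal O_n\cap\mathcal V$ is open and dense in $\mathcal V$, and we conclude as before.

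Finally, having a global cross-section is an open condition, and smooth fields which satisfy it are geodesible (see~\cite{CEP}).
\end{proof}

\end{document}
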